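\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Compact sets of Baire class $\xi$ functions]{Compact sets of Baire class $\xi$ functions and locally uniformly rotund norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

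\subjclass[2020]{Primary 46B03, 26A21; Secondary 46B26, 54H05, 54C35.}
\keywords{Baire class $\xi$ functions, Rosenthal compacta, locally uniformly rotund norms, Namioka property.}

\begin{abstract}
In 2007 Haydon, Molt\'o and Orihuela conjectured that $C(K)$ has an equivalent locally uniformly rotund norm whenever $K$ is a separable pointwise compact set of Baire class $1$ functions on a Polish space. We prove this conjecture. The norm can be taken to be pointwise lower semicontinuous, the functions may be of any Baire class $\xi$, and $K$ may be replaced by any of its closed subsets. As an application, the dual of every separable Banach space not containing $\ell_1$ has an equivalent locally uniformly rotund norm. So does every quotient of this dual, and this characterizes the separable spaces not containing $\ell_1$. We also obtain that separable Rosenthal compacta have the Namioka property, and that the pointwise and the norm topology of $C(K)$ have the same Borel sets.
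\end{abstract}

\maketitle

\section{Introduction}

A set of Baire class $1$ functions on a Polish space that is compact in the topology of pointwise convergence is called a \emph{Rosenthal compactum}. These sets are the main link between Baire class $1$ functions and Banach spaces. By a theorem of Odell and Rosenthal \cite{OR}, a separable Banach space $E$ contains no copy of $\ell_1$ iff the unit ball of $E^{**}$, viewed as a set of functions on the weak$^*$ compact unit ball of $E^*$, is a Rosenthal compactum. For the general theory see \cite{AGR, BFT, Go, T1}. Bourgain's separation rank \cite{B} comes from this circle of ideas, and Kechris and Louveau \cite{KL} made it part of a systematic theory of ranks. Elekes, Kiss and Vidny\'anszky \cite{EKV} carried that theory over to every Baire class $\xi$ by refining the topology of the domain.

The ranks describe the members of a compact set $K$ one at a time. This paper deals with a problem about $K$ as a whole, namely the geometry of the Banach space $C(K)$.

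\begin{definition}
A norm is \emph{locally uniformly rotund} (LUR) if $\|f_n\|\to\|f\|$ and $\|f_n+f\|\to 2\|f\|$ together imply $\|f_n-f\|\to 0$.
\end{definition}

Every separable Banach space has an equivalent LUR norm, while $\ell_\infty$ has none \cite[Chapter II]{DGZ}. Todorcevic \cite{T2} used trees to construct Rosenthal compacta $K$ such that $C(K)$ has no equivalent LUR norm. His compacta are not separable. In the positive direction, the split interval is covered by \cite{HJNR}, and Helly's space of monotone functions was treated in \cite{Ko, MOTV}. The closest earlier result is due to Haydon, Molt\'o and Orihuela \cite{HMO}. They proved that $C(K)$ has an equivalent pointwise lower semicontinuous LUR norm if $K$ is separable and \emph{each member of $K$ has only countably many points of discontinuity}. They conjectured that the answer to the following question is affirmative.

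\begin{question}[\cite{HMO}]\label{q:HMO}
Does $C(K)$ have an equivalent LUR norm for every separable Rosenthal compactum $K$?
\end{question}

They also pointed out that this would settle the next problem.

\begin{question}\label{q:dual}
Let $E$ be a separable Banach space not containing $\ell_1$. Does $E^*$ have an equivalent LUR norm?
\end{question}

Separability is needed here too, as Avil\'es \cite{Av} showed using James tree spaces. A third question is purely topological. A compact space $K$ has the \emph{Namioka property} if for every Baire space $B$ and every separately continuous $\varphi:B\times K\to\R$ there is a dense $G_\delta$ set $G\subseteq B$ such that $\varphi$ is continuous at each point of $G\times K$. This property also fails for some non-separable Rosenthal compacta \cite{T2}.

\begin{question}\label{q:N}
Does every separable Rosenthal compactum have the Namioka property?
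\end{question}

As far as we know, these questions have remained open. We answer all three affirmatively. The answers follow from a dichotomy, which says that in this setting $\ell_\infty=C(\beta\N)$ is the only obstruction.

\begin{theorem}\label{t:main}
Let $D$ be a countable, pointwise bounded set of real-valued Borel functions on a Polish space $X$, and let $K$ be its closure in $\R^X$. Then exactly one of the following holds.
\begin{enumerate}
\item $K$ contains a homeomorphic copy of $\beta\N$.
\item For every closed set $L\subseteq K$, the space $C(L)$ has an equivalent LUR norm that is lower semicontinuous in the topology of pointwise convergence.
\end{enumerate}
In particular, $(2)$ holds for every separable pointwise compact set $K$ of Borel functions on $X$.
\end{theorem}

By a known criterion, it suffices to place each $f\in C(L)$ in a small slice of one of countably many sets. The argument has three steps.

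In Section \ref{s:codes} we code the continuous functions by the points of a Polish space. Here we refine the topology of $X$, as in \cite{EKV}; the ranks themselves will not be needed.

In Section \ref{s:semi} we perturb finitely many codes at a time, while nearly preserving the joint range of the coded functions. In the limit the perturbed functions take the values of the original ones at other points, and this defines a compact semigroup of maps $L\to L$. If two perturbations disagree somewhere, then in the limit they single out a pair of points of $L$. We show that a minimal idempotent collapses every such pair, unless $K$ contains $\beta\N$.

In Section \ref{s:slices} we deduce that $f$ is not an average of its distant perturbations, and the Hahn--Banach theorem then provides the slice. The answers to the three questions are derived in Section \ref{s:concl}, and Section \ref{s:open} lists some problems.

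The coding in Lemma \ref{l:codes} is one direction of Godefroy's characterization of separable Rosenthal compacta \cite{Go}. The use of idempotents to build infinite combinatorial cubes goes back to Galvin and Glazer (see \cite{HS}) and to Furstenberg and Katznelson \cite{FK}. The principle that a lack of independence forces points to be proximal is familiar from tame dynamical systems \cite{Gl, KeLi}. In our situation no group acts on $L$, and the main point is to construct a semigroup to which these ideas apply.

\section{Preliminaries}

Our references are \cite{K} for descriptive set theory and \cite{DGZ} for renorming. All Banach spaces are real, and all compact spaces are Hausdorff. We write $|v|$ for the maximum norm of $v\in\R^n$. If $s$ is a finite binary sequence, then $s0$ and $s1$ denote its one-term extensions.

Let $L$ be a non-empty compact space. Norms and diameters in $C(L)$ refer to the supremum norm. A finitely supported signed measure $\nu=\sum_j c_j\delta_{y_j}$ on $L$, with the $y_j$ distinct, acts on every function $h:L\to\R$, continuous or not, by $\nu(h)=\sum_j c_jh(y_j)$. We put $\|\nu\|=\sum_j|c_j|$. A \emph{pointwise open half-space} is a set of the form $\{h\in C(L):\nu(h)>c\}$, where $\nu\ne0$ is such a measure and $c\in\R$.

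We use the slice criterion of Molt\'o, Orihuela and Troyanski \cite{MOT}, in the version for norming subspaces due to Raja \cite{R}; see also \cite{MOTV}. For the subspace of $C(L)^*$ spanned by the point evaluations it reads as follows.

\begin{theorem}[\cite{MOT, R}]\label{t:slice}
Suppose that there is a countable family $\mathcal N$ of subsets of $C(L)$ with the following property: for every $f\in C(L)$ and $\eps>0$ there are $N\in\mathcal N$ and a pointwise open half-space $H$ such that $f\in N\cap H$ and $\diam(N\cap H)\le\eps$. Then $C(L)$ has an equivalent pointwise lower semicontinuous LUR norm.
\end{theorem}

The set $L^L$ of all maps $L\to L$ is compact in the product topology, and it is a semigroup under composition. We write $Ty$ for $T(y)$ and $ST$ for $S\circ T$. The map $S\mapsto Sy$ is continuous for fixed $y$, hence $S\mapsto ST$ is continuous for fixed $T$. So the Ellis theory of compact right topological semigroups applies, see \cite[Corollary 2.6 and Theorem 2.9]{HS}.

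\begin{theorem}\label{t:ellis}
Every non-empty closed subsemigroup $\Gamma$ of $L^L$ contains an element $u$ such that $uu=u$ and $u\Gamma u$ is a group with identity element $u$.
\end{theorem}

\section{Coding the continuous functions}\label{s:codes}

Until the proof of Theorem \ref{t:main} at the end of Section \ref{s:slices}, we fix $X$, $D$ and $K$ as in that theorem, and a non-empty closed set $L\subseteq K$. The set $K$ is compact by Tychonoff's theorem. \emph{We assume that $K$ contains no copy of $\beta\N$.} This will be used only in Lemma \ref{l:fix}.

\subsection{The space of codes}

\begin{lemma}\label{l:codes}
There are a Polish space $P$ and a surjection $p\mapsto g_p$ of $P$ onto $C(K)$ such that $p\mapsto g_p(d)$ is continuous for every $d\in D$.
\end{lemma}

\begin{proof}
The map $x\mapsto(d(x))_{d\in D}$ is Borel, so by \cite[13.11]{K} it is continuous in a finer Polish topology on $X$. We equip $X$ with this topology, which does not affect $K$.

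Let $P_0$ be the topological sum of the countably many spaces $\{Q\}\times X^m$, where $m\ge1$ and $Q$ is a polynomial in $m$ variables with rational coefficients. For $r=(Q,x_1,\dots,x_m)\in P_0$ define $h_r\in C(K)$ by
\[
h_r(y)=Q(y(x_1),\dots,y(x_m)).
\]
The function $r\mapsto h_r(d)$ is continuous for $d\in D$, and the $h_r$ are dense in $C(K)$ by the Stone--Weierstrass theorem. Put
\[
P=\bigl\{(r_k)\in P_0^\N: |h_{r_k}(d)-h_{r_{k+1}}(d)|\le2^{-k}\text{ for all }k\in\N,\ d\in D\bigr\}.
\]
This set is closed in $P_0^\N$, hence Polish. As $D$ is dense in $K$, for $p=(r_k)\in P$ the sequence $h_{r_k}$ converges uniformly to some $g_p\in C(K)$, and every member of $C(K)$ arises in this way. Finally, $|g_p(d)-h_{r_k}(d)|\le2^{1-k}$, so $p\mapsto g_p(d)$ is a uniform limit of continuous functions.
\end{proof}

We fix such a $P$, with a compatible complete metric. For a tuple $\bp=(p_1,\dots,p_n)\in P^n$ and $y\in K$ we write
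\[
\bp(y)=(g_{p_1}(y),\dots,g_{p_n}(y))\in\R^n.
\]
Thus $y\mapsto\bp(y)$ is continuous for each $\bp$, and $\bp\mapsto\bp(d)$ is continuous for each $d\in D$.

\subsection{The fine topology}

\begin{definition}
The \emph{fine topology} on $P^n$ is the topology with the base consisting of the sets
\[
W(O,V)=\{\bp\in O:\bp(L)\subseteq V\},
\]
where $O\subseteq P^n$ and $V\subseteq\R^n$ are open.
\end{definition}

\begin{lemma}\label{l:fine}
The fine topology refines the product topology of $P^n$, and it has a countable base. For any indices $j_1,\dots,j_m\le n$, the map $\bp\mapsto(p_{j_1},\dots,p_{j_m})$ is continuous with respect to the fine topologies.
\end{lemma}

\begin{proof}
We have $W(O,\R^n)=O$. Since $\bp(L)$ is compact, we still get a base if $O$ runs through a countable base of $P^n$ and $V$ runs through the finite unions of rational open boxes. The preimage of $W(O,V)$ under the map in the last statement is $W(O',V')$, where $O'$ and $V'$ are the preimages of $O$ and $V$ under the corresponding coordinate maps.
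\end{proof}

For each $n\geq1$ we fix a countable base $\mathcal U_n$ of the fine topology on $P^n$.

\section{The semigroup of limit maps}\label{s:semi}

\subsection{Limit maps and splittings}

By a \emph{test} we mean a quadruple $(\bp,U,F,\eta)$, where $\bp\in P^n$ for some $n$, the set $U\subseteq P^n$ is finely open and contains $\bp$, the set $F\subseteq L$ is finite, and $\eta>0$.

\begin{definition}
A map $R\in L^L$ is a \emph{limit map} if for every test $(\bp,U,F,\eta)$ there is $\bp'\in U$ such that
\[
|\bp'(y)-\bp(Ry)|<\eta\qquad(y\in F).
\]
We denote the set of limit maps by $\Sigma$.
\end{definition}

\begin{definition}
A quadruple $(S,T,a,b)\in L^L\times L^L\times L\times L$ is a \emph{splitting} if for every test $(\bp,U,F,\eta)$ there are $\bp^0,\bp^1\in U$ and $d\in D$ such that
\begin{align*}
|\bp^0(y)-\bp(Sy)|&<\eta, & |\bp^1(y)-\bp(Ty)|&<\eta\qquad(y\in F),\\
|\bp^0(d)-\bp(a)|&<\eta, & |\bp^1(d)-\bp(b)|&<\eta.
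\end{align*}
\end{definition}

In both definitions we call the objects whose existence is required \emph{witnesses} for the test. Note that if $(S,T,a,b)$ is a splitting, then $S,T\in\Sigma$, and $(T,S,b,a)$ is also a splitting.

\begin{remark}
The following picture, which is not used in the proofs, may help. Let $K=L$ be the split interval, with points $t^-=\chi_{[0,t)}$ and $t^+=\chi_{[0,t]}$, and let $e_t\in C(K)$ be evaluation at $t\in(0,1)$. If $t'$ is slightly larger than $t$, then $e_{t'}$ takes the value $e_t(t^-)$ at both $t^-$ and $t^+$. So this perturbation acts like a map sending $t^+$ to $t^-$. At points between $t$ and $t'$, the functions $e_t$ and $e_{t'}$ take the values $e_t(t^+)$ and $e_t(t^-)$, respectively. Thus the perturbation singles out the pair $(t^+,t^-)$, and it also collapses this pair.
\end{remark}

\begin{lemma}\label{l:alg}
\ 
\begin{enumerate}
\item $\Sigma$ is a closed subsemigroup of $L^L$ containing the identity map $\id$.
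\item The set of splittings is compact.
\item If $(S,T,a,b)$ is a splitting and $R\in\Sigma$, then $(RS,RT,Ra,Rb)$ is a splitting.
\item If $(S,T,a,b)$ is a splitting and $R,R'\in\Sigma$, then $(SR,TR',a,b)$ is a splitting.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a test $(\bp,U,F,\eta)$.

(1) The tuple $\bp$ itself is a witness for $\id$. If $R$ is in the closure of $\Sigma$, choose $R_0\in\Sigma$ with $|\bp(R_0y)-\bp(Ry)|<\eta/2$ for $y\in F$. A witness for $R_0$ and the test $(\bp,U,F,\eta/2)$ is then a witness for $R$ and the given test.

Now let $R,S\in\Sigma$. Take a witness $\bp'$ for $R$ and $(\bp,U,S(F),\eta/2)$, and then a witness $\bp''$ for $S$ and $(\bp',U,F,\eta/2)$. For $y\in F$ we get
\[
|\bp''(y)-\bp(RSy)|\le|\bp''(y)-\bp'(Sy)|+|\bp'(Sy)-\bp(RSy)|<\eta.
\]

(2) The finitely many vectors $\bp(Sy)$, $\bp(Ty)$ $(y\in F)$, $\bp(a)$ and $\bp(b)$ depend continuously on $(S,T,a,b)$. So the set of splittings is closed by the same argument as in (1).

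(3) Take a witness $\bp'$ for $R$ and the test $(\bp,U,S(F)\cup T(F)\cup\{a,b\},\eta/2)$. Then take witnesses $\bp^0,\bp^1,d$ for $(S,T,a,b)$ and $(\bp',U,F,\eta/2)$. As in (1), we have $|\bp^0(y)-\bp(RSy)|<\eta$ for $y\in F$, and also
\[
|\bp^0(d)-\bp(Ra)|\le|\bp^0(d)-\bp'(a)|+|\bp'(a)-\bp(Ra)|<\eta.
\]
The estimates for $\bp^1$ are the same.

(4) Take witnesses $\bq^0,\bq^1,d$ for $(S,T,a,b)$ and the test $(\bp,U,R(F)\cup R'(F),\eta/2)$. Since $d\in D$, the sets
\[
U^i=\{\bq\in U:|\bq(d)-\bq^i(d)|<\eta/2\}\qquad(i=0,1)
\]
are finely open. Let $\bp^0$ be a witness for $R$ and $(\bq^0,U^0,F,\eta/2)$, and let $\bp^1$ be a witness for $R'$ and $(\bq^1,U^1,F,\eta/2)$. For $y\in F$ we have
\[
|\bp^0(y)-\bp(SRy)|\le|\bp^0(y)-\bq^0(Ry)|+|\bq^0(Ry)-\bp(SRy)|<\eta.
\]
Moreover, $\bp^0\in U^0$ gives $|\bp^0(d)-\bp(a)|<\eta$. Again, the estimates for $\bp^1$ are the same.
\end{proof}

\subsection{Collapsing the split pairs}

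\begin{lemma}\label{l:fix}
If $(S,T,a,b)$ is a splitting with $Sa=Ta=a$ and $Sb=Tb=b$, then $a=b$.
\end{lemma}

\begin{proof}
Suppose that $a\ne b$. We construct codes $p_s\in P$ and open sets $O_s\subseteq P$ with $p_s\in O_s$, indexed by the finite binary sequences, and points $d_n\in D$. For every $s$ of length $n$ we require the following.
\begin{itemize}
\item[(a)] $g_{p_s}(a)<1/3$ and $g_{p_s}(b)>2/3$.
\item[(b)] $\overline{O_{si}}\subseteq O_s$ and $\diam O_{si}\le2^{-n}$ for $i=0,1$.
\item[(c)] $g_p(d_n)<1/3$ for $p\in O_{s0}$, and $g_p(d_n)>2/3$ for $p\in O_{s1}$.
\end{itemize}
To start, let $O_\emptyset=P$, and choose $p_\emptyset$ with $g_{p_\emptyset}(a)=0$ and $g_{p_\emptyset}(b)=1$.

Suppose that $p_s$ and $O_s$ are given for the sequences $s$ of length $n$. List these $p_s$ as a tuple $\bp$, and let $U$ be the product of the corresponding sets $O_s$. Choose $\eta>0$ such that $g_{p_s}(a)+\eta<1/3$ and $g_{p_s}(b)-\eta>2/3$ for all these $s$. Let $\bp^0=(p_{s0})_s$, $\bp^1=(p_{s1})_s$ and $d_n$ be witnesses for the splitting and the test $(\bp,U,\{a,b\},\eta)$.

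Since $S$ and $T$ fix both $a$ and $b$, the values of $g_{p_{si}}$ at $a$ and $b$ are within $\eta$ of those of $g_{p_s}$. Hence (a) holds for the new codes. We also have
\[
g_{p_{s0}}(d_n)<g_{p_s}(a)+\eta<1/3,\qquad g_{p_{s1}}(d_n)>g_{p_s}(b)-\eta>2/3.
\]
As $p_{si}\in O_s$ and $p\mapsto g_p(d_n)$ is continuous, we can choose neighborhoods $O_{si}$ of $p_{si}$ satisfying (b) and (c). This finishes the construction.

Let $A\subseteq\N$. By (b) and completeness, some $p\in P$ belongs to $O_s$ for every initial segment $s$ of $\chi_A$. By (c), $g_p(d_n)>2/3$ for $n\in A$ and $g_p(d_n)<1/3$ for $n\notin A$. So $\{d_n:n\in A\}$ and $\{d_n:n\notin A\}$ have disjoint closures in $K$. As $A$ was arbitrary, the continuous extension $\beta\N\to K$ of the map $n\mapsto d_n$ is injective. This contradicts our assumption on $K$.
\end{proof}

\begin{proposition}\label{p:collapse}
Let $\Gamma$ be a non-empty closed subsemigroup of $\Sigma$. There is $u\in\Gamma$ such that $ua=ub$ for every splitting $(S,T,a,b)$ with $S,T\in\Gamma$.
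\end{proposition}

\begin{proof}
Take $u$ from Theorem \ref{t:ellis}, and let $(S,T,a,b)$ be as in the statement. Let $R$ and $R'$ be the inverses of $uSu$ and $uTu$ in the group $u\Gamma u$. Since $R=uR$, we have $uSR=(uSu)R=u$, and likewise $uTR'=u$. By parts (3) and (4) of Lemma \ref{l:alg},
\[
(uSR,\,uTR',\,ua,\,ub)=(u,u,ua,ub)
\]
is a splitting. The idempotent $u$ fixes $ua$ and $ub$, so Lemma \ref{l:fix} yields $ua=ub$.
\end{proof}

\subsection{A maximum principle}

For $f\in C(L)$ and $y\in L$ the function $T\mapsto f(Ty)$ is continuous on $\Sigma$, so it can be integrated with respect to any Radon measure on $\Sigma$. No measurability of the maps $T$ themselves is needed.

\begin{proposition}\label{p:max}
Let $f\in C(L)$, and let $\lambda$ be a Radon probability measure on $\Sigma$ such that
\begin{equation}\label{e:harm}
f(y)=\int f(Ty)\,d\lambda(T)\qquad(y\in L).
\end{equation}
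Then $f(a)=f(b)$ for every splitting $(\id,T,a,b)$ with $T\in\supp\lambda$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the smallest closed subsemigroup of $\Sigma$ containing $\id$ and $\supp\lambda$. Put
\[
\Lambda=\{(a,b)\in L^2:(S,T,a,b)\text{ is a splitting for some }S,T\in\Gamma\}.
\]
This set is symmetric, and we may assume that it is non-empty. By Lemma \ref{l:alg} it is compact, and $(Ra,Rb)\in\Lambda$ whenever $(a,b)\in\Lambda$ and $R\in\Gamma$. Let
\[
m=\max\{f(a)-f(b):(a,b)\in\Lambda\},
\]
and let $\Lambda'$ be the non-empty compact set of those pairs in $\Lambda$ at which the maximum is attained. By symmetry it suffices to prove that $m=0$.

Let $(a,b)\in\Lambda'$. The continuous function $T\mapsto f(Ta)-f(Tb)$ is at most $m$ on $\supp\lambda$, and by \eqref{e:harm} its integral is $m$. So it is equal to $m$ on $\supp\lambda$. Therefore the set
\[
\Gamma'=\{R\in\Gamma:(Ra,Rb)\in\Lambda'\text{ for every }(a,b)\in\Lambda'\}
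\]
contains $\supp\lambda$. It also contains $\id$, it is closed, and it is closed under composition. Hence $\Gamma'=\Gamma$.

Now take $u\in\Gamma$ from Proposition \ref{p:collapse}, and any $(a,b)\in\Lambda'$. Then $(ua,ub)\in\Lambda'$ and $ua=ub$, so $m=f(ua)-f(ub)=0$.
\end{proof}

\section{Small slices}\label{s:slices}

For $U\subseteq P^n$ let
\[
N(U)=\{g_{p_1}|_L:(p_1,\dots,p_n)\in U\}\subseteq C(L).
\]
We will verify the hypothesis of Theorem \ref{t:slice} for the countable family
\[
\mathcal N=\{N(U):n\ge1,\ U\in\mathcal U_n\}.
\]
Fix $f\in C(L)$ and $\eps>0$. Let $\Delta$ be the set of all $T\in\Sigma$ for which there is a splitting $(\id,T,a,b)$ with $|f(a)-f(b)|\ge\eps$. By Lemma \ref{l:alg}(2), the set $\Delta$ is compact.

\begin{lemma}\label{l:HB}
There are a finitely supported signed measure $\nu\ne0$ on $L$ and $c\in\R$ such that $\nu(f)>c$, and $\nu(f\circ T)<c$ for every $T\in\Delta$.
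\end{lemma}

\begin{proof}
If $\Delta=\emptyset$, take $\nu=\delta_y$ and $c=f(y)-1$ for any $y\in L$. Otherwise, let $C\subseteq\R^L$ be the set of all functions
\[
y\mapsto\int f(Ty)\,d\lambda(T),
\]
where $\lambda$ is a Radon probability measure on $\Delta$. It is a continuous affine image of the weak$^*$ compact convex set of these measures, so it is compact and convex. It contains $f\circ T$ for every $T\in\Delta$.

The support of each $\lambda$ is a non-empty subset of $\Delta$, so $f\notin C$ by Proposition \ref{p:max}. Hence $f$ is strictly separated from $C$ by a continuous linear functional on $\R^L$. Every such functional is a finite linear combination of evaluations.
\end{proof}

Fix $\nu$ and $c$ as in the lemma, and let $H=\{h\in C(L):\nu(h)>c\}$. Then $f\in H$.

\begin{proposition}\label{p:slice}
There is $N\in\mathcal N$ such that $f\in N$ and $\|h-f\|\le\eps$ for every $h\in N\cap H$.
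\end{proposition}

\begin{proof}
Suppose not. We will find $T\in\Delta$ with $\nu(f\circ T)\ge c$, contradicting Lemma \ref{l:HB}.

For a tuple $\bp$, a finely open set $U$ containing $\bp$, and $\eta>0$, let $Z(\bp,U,\eta)$ be the set of all $(T,a,b)\in L^L\times L\times L$ with the following three properties.
\begin{itemize}
\item[(a)] There is $\bp'\in U$ such that $|\bp'(y)-\bp(Ty)|<\eta$ for every $y\in L$.
\item[(b)] $b=Ta$ and $|f(a)-f(b)|>\eps-\eta$.
\item[(c)] $\nu(f\circ T)>c-\eta$.
\end{itemize}

First we show that any finitely many of these sets, say $Z(\bp_j,U_j,\eta_j)$ for $1\le j\le k$, have a common element. By the Tietze extension theorem there is $p_*\in P$ with $g_{p_*}|_L=f$. Let $\bp=(p_*,\bp_1,\dots,\bp_k)\in P^n$ be the concatenated tuple, and let $\eta=\min_j\eta_j/(1+\|\nu\|)$. By Lemma \ref{l:fine} there is $U\in\mathcal U_n$ containing $\bp$ such that every $\bp'\in U$ satisfies two conditions: for each $j$ its block corresponding to $\bp_j$ lies in $U_j$, and $\bp'(L)$ lies in the open $\eta$-neighborhood of $\bp(L)$.

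We have $f\in N(U)$. So, by our assumption, there is $\bp'=(p'_1,\dots,p'_n)\in U$ such that $h=g_{p'_1}|_L$ satisfies $\nu(h)>c$ and $|h(a)-f(a)|>\eps$ for some $a\in L$. For each $y\in L$ choose a point $Ty\in L$ with
\begin{equation}\label{e:T}
|\bp'(y)-\bp(Ty)|<\eta,
\end{equation}
and put $b=Ta$. The blocks of $\bp'$ show that (a) holds for every $j$. The first coordinate of \eqref{e:T} says that $|h(y)-f(Ty)|<\eta$ on $L$. Therefore
\[
|f(a)-f(b)|>\eps-\eta\qquad\text{and}\qquad\nu(f\circ T)>c-\|\nu\|\eta,
\]
which gives (b) and (c) for every $j$.

By compactness we can now fix a triple $(T,a,b)$ lying in the closure of every set $Z(\bp,U,\eta)$. It satisfies
\begin{equation}\label{e:limit}
|f(a)-f(b)|\ge\eps\qquad\text{and}\qquad\nu(f\circ T)\ge c.
\end{equation}

It remains to check that $(\id,T,a,b)$ is a splitting. Let $(\bp,U,F,\eta)$ be a test. Choose $(T_0,a_0,b_0)\in Z(\bp,U,\eta/3)$ so close to $(T,a,b)$ that the numbers
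\[
|\bp(T_0y)-\bp(Ty)|\quad(y\in F),\qquad|\bp(a_0)-\bp(a)|,\qquad|\bp(b_0)-\bp(b)|
\]
are all less than $\eta/3$. Let $\bp'\in U$ be given by (a) for $T_0$. Since $D$ is dense in $K$, there is $d\in D$ with
\[
|\bp(d)-\bp(a_0)|<\eta/3\qquad\text{and}\qquad|\bp'(d)-\bp'(a_0)|<\eta/3.
\]
We claim that $\bp^0=\bp$, $\bp^1=\bp'$ and $d$ are witnesses. The condition on $\bp^0(y)$ is trivial. We also have $|\bp'(y)-\bp(Ty)|<2\eta/3$ for $y\in F$, and $|\bp(d)-\bp(a)|<2\eta/3$. Finally, $b_0=T_0a_0$ gives
\[
|\bp'(d)-\bp(b)|\le|\bp'(d)-\bp'(a_0)|+|\bp'(a_0)-\bp(T_0a_0)|+|\bp(b_0)-\bp(b)|<\eta.
\]
So $(\id,T,a,b)$ is a splitting. By \eqref{e:limit} we get $T\in\Delta$ and $\nu(f\circ T)\ge c$, the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose that (1) fails, and let $L\subseteq K$ be closed and non-empty. By Proposition \ref{p:slice}, for every $f\in C(L)$ and $\eps>0$ there are $N\in\mathcal N$ and a pointwise open half-space $H$ with $f\in N\cap H$ and $\diam(N\cap H)\le2\eps$. So (2) follows from Theorem \ref{t:slice}.

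If (1) holds and $L\subseteq K$ is a copy of $\beta\N$, then $C(L)$ is isometric to $\ell_\infty$, which has no equivalent LUR norm. So (2) fails.

For the last statement, let $K$ be a separable pointwise compact set of Borel functions, and let $D$ be a countable dense subset. Then $D$ is pointwise bounded. There are at most $2^\omega$ Borel functions on $X$, while $\beta\N$ has $2^{2^\omega}$ points, so (1) fails.
\end{proof}

\section{Conclusion}\label{s:concl}

Theorem \ref{t:main} contains an affirmative answer to Question \ref{q:HMO}.

\begin{corollary}\label{c:HMO}
Let $1\le\xi<\omega_1$, and let $L$ be a closed subset of a separable pointwise compact set of Baire class $\xi$ functions on a Polish space. Then $C(L)$ has an equivalent pointwise lower semicontinuous LUR norm.
\end{corollary}

Allowing $\xi>1$ gives no new compact spaces up to homeomorphism, by a refinement of the topology and the results of \cite{BFT}. The passage to closed subsets does add something, since $L$ need not be separable. It turns the answer to Question \ref{q:dual} into a characterization.

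\begin{corollary}
A separable Banach space $E$ contains no isomorphic copy of $\ell_1$ iff every quotient of $E^*$ has an equivalent LUR norm. In particular, $E^*$ has an equivalent LUR norm whenever $E$ is separable and does not contain $\ell_1$.
\end{corollary}

\begin{proof}
If $\ell_1$ embeds into $E$, then $\ell_\infty$ is isomorphic to a quotient of $E^*$, and this quotient has no equivalent LUR norm.

Conversely, suppose that $E$ does not contain $\ell_1$. Let $X$ be the closed unit ball of $E^*$ with the weak$^*$ topology, which is compact and metrizable. Let $K$ be the closed unit ball of $E^{**}$ with the weak$^*$ topology, regarded as a compact subset of $\R^X$. The members of $K$ are of Baire class $1$ by \cite{OR}, and $K$ is separable by Goldstine's theorem.

For a closed subspace $W\subseteq E^*$ put $L=K\cap W^\perp$. This is the unit ball of the dual of $E^*/W$, so $E^*/W$ embeds linearly and isometrically into $C(L)$. Now restrict the norm given by Corollary \ref{c:HMO}.
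\end{proof}

The same method applies to all definable subspaces of $\ell_\infty$.

\begin{corollary}
Let $Y$ be a closed subspace of $\ell_\infty$ that is an analytic subset of $\R^\N$. If $Y$ contains no isomorphic copy of $\ell_1(2^\omega)$, then $Y$ has an equivalent LUR norm.
\end{corollary}

\begin{proof}
Let $\pi$ be a continuous map from a Polish space $X$ onto $Y\subseteq\R^\N$, and let $D$ consist of the coordinate functions of $\pi$. The closure $K$ of $D$ in $\R^X$ is homeomorphic to the weak$^*$ closure of the coordinate functionals in the unit ball of $Y^*$, and $Y$ embeds linearly and isometrically into $C(K)$.

Suppose that $K$ contains $\beta\N$. As $\beta\N$ maps continuously onto the separable space $[0,1]^{2^\omega}$, so does the weak$^*$ unit ball of $Y^*$, by the Tietze extension theorem. Talagrand \cite{Ta} proved that if $\kappa$ has uncountable cofinality and the dual ball maps continuously onto $[0,1]^\kappa$, then the space contains $\ell_1(\kappa)$. This contradicts our assumption, so Theorem \ref{t:main}(2) applies.
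\end{proof}

Finally we answer Question \ref{q:N}. The two deductions below are standard, compare \cite[Chapter VII]{DGZ} and \cite{Ed}. We include them since they follow quickly from Proposition \ref{p:slice}.

\begin{corollary}
Let $L$ be a closed subset of a separable pointwise compact set of Borel functions on a Polish space. Then $L$ has the Namioka property, and the pointwise, weak and norm topologies of $C(L)$ have the same Borel sets.
\end{corollary}

\begin{proof}
Enumerate $\mathcal N$ as $(N_k)_{k\in\N}$. Note that taking the pointwise closure does not increase the diameter of a subset of $C(L)$.

Let $B$ be a Baire space, and let $\varphi:B\times L\to\R$ be separately continuous. The map $\Phi(b)=\varphi(b,\cdot)$ is continuous from $B$ to the pointwise topology of $C(L)$. Fix $\eps>0$. Let $B_k$ be the set of those $b\in B$ for which there is a pointwise open set $H$ with $\Phi(b)\in N_k\cap H$ and $\diam(N_k\cap H)\le\eps$. The sets $B_k$ cover $B$. So every non-empty open set has a non-empty open subset $O$ in which some $B_k$ is dense. Pick $b\in B_k\cap O$, with a corresponding set $H$. Then $O\cap\Phi^{-1}(H)$ is non-empty and open, and $\Phi$ maps it into the pointwise closure of $N_k\cap H$.

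Thus the union of the open sets whose image has diameter at most $\eps$ is dense in $B$. Intersecting these unions over $\eps=1/m$, we get a dense $G_\delta$ set $G$ at whose points $\Phi$ is norm continuous. Hence $\varphi$ is continuous at each point of $G\times L$.

Now let $V\subseteq C(L)$ be norm open. Let $C_k$ be the pointwise closure of $N_k$, and let $O_k$ be the union of all pointwise open sets $H$ with $C_k\cap H\subseteq V$. For such open sets $H$, and indeed for all pointwise open $H$, the set $C_k\cap H$ lies in the pointwise closure of $N_k\cap H$. Since closed balls are pointwise closed, Proposition \ref{p:slice} gives $V=\bigcup_k(C_k\cap O_k)$. So $V$ is Borel in the pointwise topology. The weak topology lies between the other two.
\end{proof}

\section{Open problems}\label{s:open}

By \cite{T2}, separability cannot simply be omitted from Corollary \ref{c:HMO}. We do not know whether it can be replaced by definability.

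\begin{question}
Let $X$ and $Z$ be Polish spaces, and let $F:Z\times X\to\R$ be Borel. Suppose that $K=\{F(z,\cdot):z\in Z\}$ is a pointwise compact set of Baire class $1$ functions. Does $C(K)$ have an equivalent LUR norm?
\end{question}

The family $\mathcal N$ is explicit, but the measures $\nu$ that cut out the slices are obtained by compactness. It would be interesting to control them by means of the ranks of \cite{KL} and \cite{EKV}.

\begin{question}
Let $K$ be a separable pointwise compact set of Baire class $\xi$ functions. Can the slices of Proposition \ref{p:slice} be produced by a transfinite derivation whose length is bounded in terms of $\sup_{y\in K}\alpha_\xi(y)$, where $\alpha_\xi$ is the separation rank of \cite{EKV}?
\end{question}

\end{document}
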